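\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bool}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Xb}{\mathbf{X}}
\newcommand{\hb}{\mathbf{h}}
\newcommand{\wt}[1]{\widetilde{#1}}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator*{\E}{\mathbb{E}}

\title{Polynomial Lower Bounds for (Multi-Round)\\ Deterministic Graph Sketches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study graph connectivity in the distributed sketching model and its multi-round version, the broadcast congested clique. Each of $n$ players is a vertex, knows its own neighbors, and writes $s$ bits on a common board in every round. With shared randomness, one round and $s=O(\log^3 n)$ suffice. For deterministic protocols, no lower bound above $\log^3 n$ was known even for one round.

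Our main result is that deterministic $r$-round protocols need $s\ge n^{2^{-O(r)}}$, up to an additive $\log n$. Any constant number of rounds therefore requires polynomially long messages, and polylogarithmic messages require $\Omega(\log\log n)$ rounds. To our knowledge this is the first superconstant round lower bound for connectivity with messages of $\log n$ bits. For one round we prove $s=\Omega((n/\log n)^{1/3})$. The bounds extend to estimating the number of connected components to within $\eps n$, with $\Theta(1/\eps)$ in place of $n$.
\end{abstract}

\tableofcontents

\section{Introduction}

Many small-space graph algorithms have to find connected components from pieces of a graph that are never seen together. The cost of doing so depends sharply on the randomness that is available.

\paragraph{Random order.} If the edges arrive in random order, components of size $k$ can be collected using $k^{O(k)}\operatorname{polylog} n$ bits~\cite{PS18,CKKP22}. Chiplunkar, Kallaugher, Kapralov and Price~\cite{CKKP22} showed that the factorial dependence is necessary when edges arrive in randomly ordered pairs. Their proof analyzes a game with $n$ players, each holding a local piece of the graph. Assadi and Sundaresan~\cite{AS23} proved an exponential lower bound for counting components in fully random order.

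\paragraph{Shared coins.} If the algorithm has shared random bits, the order and the component sizes stop mattering. Ahn, Guha and McGregor~\cite{AGM12} showed that each vertex can compress its neighborhood to $O(\log^3 n)$ bits so that all components can be recovered from these sketches. This length is optimal~\cite{NY19,Yu21}.

\paragraph{No randomness.} The known deterministic protocols with short messages use interaction instead. Montealegre and Todinca~\cite{MT16} find the components in $r$ rounds with messages of $O(n^{1/r}\log n)$ bits. Jurdzi\'nski and Nowicki~\cite{JN17} use $O(\log n/\log\log n)$ rounds with messages of $O(\log n)$ bits.

\medskip
Lower bounds are known in the first two settings, but almost nothing has explained the cost of the third. This paper addresses the following question:
\begin{quote}
Can connectivity be decided without randomness, using short messages and a constant number of rounds?
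\end{quote}
The one-round case goes back to Becker et al.~\cite{BMN11}. Holm and Lolck~\cite{HL26} recently recorded that it is still open whether determinism forces anything beyond the randomized $\Omega(\log^3 n)$ bound. With several rounds, the $\Omega(\log n)$ round bound of Pai and Pemmaraju~\cite{PP19} for one-bit messages becomes trivial once messages have $\log n$ bits. We answer the question in the negative.

\paragraph{The model.} The input is a simple graph on $[n]$. Vertex $v$ knows $n$, its name, and the names of its neighbors. An \emph{$(r,s)$-protocol} has $r$ rounds. In each round every vertex writes $s$ bits on a board, as a deterministic function of its neighborhood and of what was written in earlier rounds. A referee then reads the board and announces the answer, which must be correct on every graph. For $r=1$ this is the distributed sketching model, and in general it is the broadcast congested clique with bandwidth $s$.

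\begin{theorem}[Main result; informal version of Theorem~\ref{thm:main}]
An $(r,s)$-protocol for connectivity with $s\ge\log n$ has $s\ge n^{2^{-O(r)}}$. In particular, messages of $\operatorname{polylog} n$ bits require $\Omega(\log\log n)$ rounds.
\end{theorem}

Together with~\cite{MT16}, this shows that for every fixed $r$ the deterministic message length is $n^{\Theta(1)}$. The same round bound holds for computing a spanning forest, a minimum spanning forest or the component labels. Even if the output is distributed among the vertices, one more round of $O(\log n)$-bit messages lets the referee decide connectivity. For a single round we obtain a much better exponent.

\begin{theorem}[One-round lower bound; informal version of Theorem~\ref{thm:one}]
Deterministic sketches for connectivity need $\Omega((n/\log n)^{1/3})$ bits per vertex.
\end{theorem}

\paragraph{Application to component counting.} The problem that motivated~\cite{PS18,CKKP22} is to estimate the number of components to within $\eps n$. One deterministic round with $O(\eps^{-1}\log n)$-bit messages solves it, and we show that the polynomial dependence on $1/\eps$ is necessary.

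\begin{theorem}[Counting components; informal version of Theorem~\ref{thm:count}]
For every fixed $r$, estimating the number of components to within $\eps n$ in $r$ deterministic rounds requires messages of $(1/\eps)^{\Omega(1)}$ bits.
\end{theorem}

\paragraph{Lower bounds without a hard distribution.} Two standard methods are unavailable. No fixed input distribution is hard, because the sketch of~\cite{AGM12} with a suitable fixed seed succeeds on most of it. Splitting the vertices between two parties does not help either, because two parties can exchange a spanning forest using $O(\log n)$ bits per vertex. We instead build the hard graphs from the protocol's own message functions. One ingredient is the hypercontractive inequality that drives the lower bound of~\cite{CKKP22}. There it controls an average over inputs, whereas we use it to get a guarantee for every input.

The bounds are not known to be tight. For polylogarithmic messages the round complexity now lies between $\Omega(\log\log n)$ and $O(\log n/\log\log n)$, and we do not know whether the one-round exponent $1/3$ can be raised.

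\subsection{Related work}
The closest lower bound is that of Robinson and Tan~\cite{RT26}. They show that one-round deterministic protocols for $k$-edge connectivity need $\Omega(k)$ bits, for superconstant $k=O(\sqrt n)$. This gives nothing for connectivity itself. Our one-round graphs follow the general layout of~\cite{NY19,Yu21,RT26}, in which many vertices have private neighbors as well as neighbors in a small shared set. Holm and Lolck~\cite{HL26} improve on the naive deterministic sketch. With private coins, one round of $\wt O(\sqrt n)$-bit messages suffices~\cite{HKTZZ19}.

Round elimination in the broadcast model has been used for maximal independent sets and matchings~\cite{AKZ22}. Those bounds hold for randomized protocols, so the same argument cannot apply to connectivity. Tradeoffs between rounds and deterministic cost for finding spanning forests are known for linear and OR queries~\cite{ACK21}. In our model the messages are arbitrary functions.

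We use the spread lemma of Alweiss, Lovett, Wu and Zhang~\cite{ALWZ21}, as sharpened in~\cite{FKNP21}, together with the density increment argument that usually accompanies it. Lemma~\ref{lem:absorb} is similar in spirit to the pointwise uniformity lemmas used in lifting theorems~\cite{GPW20}. Lemma~\ref{lem:cover} is a simultaneous-message form of the counting argument behind deterministic lower bounds for finding a missing item~\cite{CGS22,Sto23}.

\section{Warm-up: one round}\label{sec:warmup}

A vertex with $s$ bits can name several of its neighbors, so we cannot hope to hide all of its edges. The following lemma says that after conceding at most $s$ neighbors, we can move the remaining ones into a small random set without changing the message. It is proved in Section~\ref{sec:cores}. Logarithms are to base $2$.

\begin{lemma}[Cores and petals]\label{lem:cores}
There is an absolute constant $K$ with the following property. Let $q\ge1$, let $f_1,\dots,f_N:2^\Omega\to\bool^q$, and suppose $|\Omega|\ge 2N(q+1)$. Then there are pairwise disjoint \emph{cores} $T_1,\dots,T_N\subseteq\Omega$, each of size at most $q$, and values $\gamma_1,\dots,\gamma_N$ such that the following holds. Call a nonempty set $P\subseteq\Omega\setminus T_i$ a \emph{petal for $i$} if $f_i(T_i\cup P)=\gamma_i$. For every $i$ and all positive integers $\lambda,b$ with
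\[
\lambda Kq\log(2q)\le b\le|\Omega|,
\]
a uniformly random $b$-subset of $\Omega$ contains a petal for $i$ with probability at least $1-2^{-\lambda}$.
\end{lemma}

\begin{theorem}[One-Round Lower Bound]\label{thm:one}
There is an absolute constant $C$ such that no $(1,s)$-protocol decides connectivity on $n\ge Cs^3\log(2s)$ vertices.
\end{theorem}

\begin{proof}
Let $b=\lceil 3Ks\log(2s)\rceil$ and $N=4bs+2$. Set aside vertices $o_0,o_1$, $c_1,\dots,c_N$ and $a_1,\dots,a_N$, and let $\Omega$ be the rest. If $C$ is large enough then $|\Omega|\ge2N(s+1)\ge 8bs$. For $S\subseteq\Omega$, let $f_i(S)$ be the message of $c_i$ when its neighborhood is $S\cup\{a_i\}$. Apply Lemma~\ref{lem:cores} to these functions.

Choose disjoint $b$-subsets $B_0,B_1\subseteq\Omega$ uniformly at random. Call $i$ \emph{good} if $T_i$ misses $B_0\cup B_1$ and there are petals $P_i^0\subseteq B_0$ and $P_i^1\subseteq B_1$ for $i$. An index fails to be good with probability at most $2bs/|\Omega|+2/8\le1/2$. We can therefore fix $B_0,B_1$ so that the set $J$ of good indices has $|J|>2bs$.

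For $y,z\in\bool^J$, let $G(y,z)$ have the following edges.
\begin{itemize}
\item $o_0$ is joined to all of $B_0$, and $o_1$ to all of $B_1$.
\item For $i\in J$, the vertex $c_i$ is joined to $T_i\cup P_i^{y_i}\cup\{a_i\}$, and $a_i$ is joined to $o_{z_i}$.
\item Every vertex not yet mentioned is joined to $o_0$.
\end{itemize}
Every vertex is connected to $o_0$ or to $o_1$. The cores are disjoint from each other and from $B_0\cup B_1$, so $o_0$ and $o_1$ are connected exactly when $y_i\ne z_i$ for some $i$. Thus $G(y,z)$ is connected if and only if $y\ne z$.

Each $c_i$ with $i\in J$ always sends $\gamma_i$. The neighborhoods of the vertices in $B_0\cup B_1$ depend only on $y$, and those of all remaining vertices depend only on $z$. The vertices of $B_0\cup B_1$ send $2bs<|J|$ bits in total, so they send the same bits on two distinct strings $y,y'$. The disconnected graph $G(y,y)$ and the connected graph $G(y',y)$ then produce the same board.
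\end{proof}

These graphs are easy in two rounds. The first round exposes the cores, after which each $c_i$ can name a neighbor outside its core. To survive a second round, the edges hidden in the first must themselves form a hard instance.

\section{Technical Overview}\label{sec:overview}

We eliminate one round at a time. Given the first-round functions on $n$ vertices, we want to encode graphs $X$ on $\nu=n^{\Omega(1)}$ \emph{virtual} vertices so that the first round reveals nothing. Each virtual vertex is represented by $\operatorname{poly}(s)$ real vertices, which it can simulate in later rounds. This section is informal, and the proofs do not depend on it.

\paragraph{Tokens.} By Lemma~\ref{lem:cores}, a vertex with its core can be attached to any of several small blocks of vertices without changing its message. We call such vertices \emph{columns}. Now regard a whole block as one player whose input is the set of columns attached to it. A second application of the lemma lets a block, with its own core, be attached to any of several sets of columns without changing its messages. So we have two kinds of \emph{tokens} that can be moved silently. A virtual edge is an attachment of a block to a set of columns. Seen from either end, it looks the same as the attachment of a token.

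\paragraph{Absorbing the input.} The real vertices representing a virtual vertex see its virtual edges, so their messages would ordinarily vary with $X$. We give them many tokens as well. Their message functions cannot tell virtual edges from tokens, because we assign these roles at random. A Fourier argument shows that for \emph{every} setting of the virtual edges, some setting of the tokens restores a fixed message. The setting used, which we call the \emph{state}, can be taken from a list short enough that the virtual vertex can afford to announce it in the next round.

\paragraph{Disposing of the tokens.} An unused token must be attached somewhere else, and whatever receives it learns about $X$. This is a real obstacle. A player who sees all unused tokens might announce a seed for which the sketch of~\cite{AGM12} succeeds on $X$. Then no choice of $X$ would survive round two.

We use many copies of the virtual instance, and route their unused tokens through a tree of depth two. The middle nodes, or \emph{relays}, absorb what they receive using tokens of their own. Only the first-round message $h$ of the root is left uncontrolled. For each possible $h$, and in each copy, the induction hypothesis supplies a family of virtual graphs that is hard if the root says $h$. The root would like to choose a value of $h$ against which no copy has been prepared. However, it only sees the states of the relays, and each state is a short summary of many copies. A counting argument finds relay states that are compatible with every $h$: whatever the root says, some copy may have been prepared against it.

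\paragraph{Avoiding circularity.} The other copies also speak in later rounds, and we choose their contents last. This causes no difficulty because we define a family to be hard when it defeats \emph{all} protocols with the remaining number of rounds. The family prepared against $h$ then depends only on the second-round functions, and these are determined by $h$.

\section{Lower Bounds}\label{sec:lb}

This section proves the main theorem. Throughout, $s_0$ is a sufficiently large absolute constant.

\begin{theorem}[Connectivity Lower Bound]\label{thm:main}
Let $r\ge1$ and $s\ge\max\{s_0,\log n\}$. If an $(r,s)$-protocol decides connectivity on $n$ vertices, then
\[
s\ge n^{1000^{-r}}.
\]
\end{theorem}

It follows from Theorem~\ref{thm:one} and the next lemma.

\begin{lemma}[Round elimination]\label{lem:main}
Let $r\ge1$, $s\ge\max\{s_0,\log n\}$, $\nu\ge s^8$ and $n\ge\nu^{120}$. If an $(r+1,s)$-protocol decides connectivity on $n$ vertices, then an $(r,s^8)$-protocol decides connectivity on $\nu$ vertices.
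\end{lemma}

Section~\ref{sec:notation} defines hard families. Sections~\ref{sec:cores}--\ref{sec:cover} prove three combinatorial lemmas. We construct the graphs in Section~\ref{sec:graphs}, prove Lemma~\ref{lem:main} in Section~\ref{sec:mainlemma}, and deduce Theorem~\ref{thm:main} in Section~\ref{sec:proof}.

\subsection{Notation}\label{sec:notation}
We write $N_X(v)$ for the neighborhood of $v$ in a graph $X$. Message functions are taken to be defined for every possible content of the board, by extending them arbitrarily if necessary.

\begin{definition}[Hard family]
A family $\Xc$ of graphs on a common vertex set is \emph{$(r,s)$-hard} if no $(r,s)$-protocol decides connectivity correctly on all graphs in $\Xc$. We allow $r=0$, in which case the referee's answer is constant.
\end{definition}

A hard family always contains both a connected and a disconnected graph.

\begin{claim}\label{cl:hard}
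Let $\Xc$ be $(r,s)$-hard with $r\ge1$. For each vertex $v$, let $\varphi_v$ map neighborhoods of $v$ to strings of $s$ bits. Then $\Xc$ has an $(r-1,s)$-hard subfamily on which $\varphi_v(N_X(v))$ is constant for every $v$.
\end{claim}
\begin{proof}
Partition $\Xc$ by the value of $(\varphi_v(N_X(v)))_v$. Suppose every part has an $(r-1,s)$-protocol. The vertices can write these values in round one and then run the protocol for the resulting part. This is an $(r,s)$-protocol for $\Xc$, a contradiction.
\end{proof}

\subsection{Cores and petals (Lemma~\ref{lem:cores})}\label{sec:cores}
A nonempty family $\Fc$ of subsets of $\Omega$ is \emph{$\kappa$-spread} if every set $S$ is contained in at most a $\kappa^{-|S|}$ fraction of its members. We use the following known result.

\begin{lemma}[Spread lemma~\cite{ALWZ21,FKNP21}]\label{lem:spread}
There is an absolute constant $K_0$ such that the following holds. Let $k\ge2$, and let $\Fc$ be a $\kappa$-spread family of subsets of $\Omega$ of size at most $k$. If $K_0\kappa^{-1}|\Omega|\log k\le b\le|\Omega|$, then a uniformly random $b$-subset of $\Omega$ contains a member of $\Fc$ with probability at least $1/2$.
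\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:cores}]
Let $k=q+1$. We choose the cores in order. Given $T_1,\dots,T_{i-1}$, let $\Omega_i$ be $\Omega$ with these sets removed, so that $|\Omega_i|\ge|\Omega|/2\ge k$. Let $\gamma_i$ be the most common value of $f_i$ on $k$-subsets of $\Omega_i$, and let $\Gc$ be the family of $k$-subsets with this value. Write $\Gc(T)$ for the members of $\Gc$ that contain $T$, and put $\kappa=|\Omega_i|/(2k)$.

Let $T_i\subseteq\Omega_i$ be maximal subject to $|\Gc(T_i)|\ge\kappa^{-|T_i|}|\Gc|$. The empty set satisfies this inequality, so $T_i$ exists. We have
\[
\Big(\frac{2k}{|\Omega_i|}\Big)^{|T_i|}2^{-q}\binom{|\Omega_i|}{k}
\le|\Gc(T_i)|\le
\Big(\frac{k}{|\Omega_i|}\Big)^{|T_i|}\binom{|\Omega_i|}{k},
\]
and hence $|T_i|\le q<k$. So every member of $\Fc=\{S\setminus T_i:S\in\Gc(T_i)\}$ is nonempty and is a petal for $i$. By maximality, every nonempty $S$ disjoint from $T_i$ satisfies
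\[
|\Gc(T_i\cup S)|<\kappa^{-|T_i|-|S|}|\Gc|\le\kappa^{-|S|}|\Gc(T_i)|.
\]
Thus $\Fc$ is $\kappa$-spread, with $\kappa\ge|\Omega|/(4k)$.

Let $b_0=\lceil4K_0k\log k\rceil$, which is at most $Kq\log(2q)$ for a suitable $K$. By Lemma~\ref{lem:spread}, a random $b_0$-subset of $\Omega$ contains a petal with probability at least $1/2$. For $b\ge\lambda b_0$, a uniform $b$-subset can be sampled by taking the union of $\lambda$ independent $b_0$-subsets and adding random elements. It contains no petal with probability at most $2^{-\lambda}$.
\end{proof}

\subsection{Absorbing an arbitrary input}\label{sec:absorb}
For a nonempty $A\subseteq\bool^U$ and $S\subseteq U$, let $\chi_S(x)=(-1)^{\sum_{u\in S}x_u}$ and $\wt A(S)=\E_{x\in A}\chi_S(x)$. If $A$ has density $\alpha$, its indicator function has Fourier coefficients $\alpha\wt A(S)$. The hypercontractive inequality of~\cite{KKL88} (see also~\cite{GKKRW07,CKKP22}) states that for $\delta\in[0,1]$,
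\begin{equation}\label{eq:kkl}
\sum_{S\subseteq U}\delta^{|S|}\big(\alpha\wt A(S)\big)^2\le\alpha^{2/(1+\delta)}.
\end{equation}

\begin{lemma}[Absorption]\label{lem:absorb}
Let $q,k\ge1$, let $F:\bool^U\to\bool^q$, and let $I$ be a uniformly random $k$-subset of $U$. With probability at least $1-8k\sqrt{q/|U|}$, there are a value $\gamma$ and a map $\out:\bool^I\to\bool^{U\setminus I}$, taking at most $k2^{q+1}$ values, such that
\[
F(x,\out(x))=\gamma\qquad\text{for every }x\in\bool^I.
\]
\end{lemma}

\begin{proof}
Let $\theta=k\sqrt{q/|U|}$. We may assume $\theta\le1/8$. Let $\gamma$ be the most common value of $F$, and let $A=F^{-1}(\gamma)$ have density $\alpha\ge2^{-q}$. Taking $\delta=1/q$ in~\eqref{eq:kkl} gives $\sum_Sq^{-|S|}\wt A(S)^2\le\alpha^{-2/q}\le4$. By Cauchy--Schwarz, for $1\le j\le k$,
\[
\E_I\sum_{S\subseteq I,\,|S|=j}|\wt A(S)|
=\frac{\binom kj}{\binom{|U|}{j}}\sum_{|S|=j}|\wt A(S)|
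\le\frac{\binom kj}{\binom{|U|}{j}^{1/2}}\cdot2q^{j/2}\le2\theta^j.
\]
The last step uses $\binom kj\le k^j$ and $\binom kj/\binom{|U|}j\le(k/|U|)^j$. Summing over $j$ and applying Markov's inequality, with probability at least $1-8\theta$ we have $\sum_{\emptyset\ne S\subseteq I}|\wt A(S)|\le1/2$.

Fix such an $I$. For every $x\in\bool^I$ and uniform $y\in\bool^{U\setminus I}$,
\[
\Pr_y[(x,y)\in A]=\alpha\sum_{S\subseteq I}\wt A(S)\chi_S(x)\ge\alpha/2\ge2^{-q-1}.
\]
A list of $k2^{q+1}$ independent uniform strings $y$ therefore fails to contain a completion of a given $x$ with probability at most $e^{-k}$. Since $2^ke^{-k}<1$, some list contains a completion of every $x$. Let $\out(x)$ be the first one in that list.
\end{proof}

\subsection{Covering all messages}\label{sec:cover}

\begin{lemma}[Covering]\label{lem:cover}
Let $H$ be a nonempty set with $|H|<2^g$. Let $\mu_1,\dots,\mu_g$ be functions on $H^t$, each taking at most $2^t$ values. Then there are values $a_1,\dots,a_g$, with $a_i$ in the image of $\mu_i$, such that every $h\in H$ is a coordinate of some tuple in $\bigcup_i\mu_i^{-1}(a_i)$.
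\end{lemma}

\begin{proof}
Let $H_0=H$, and define $a_i$ and $H_i$ in order. If $H_{i-1}$ is empty, choose any $a_i$ in the image and let $H_i$ be empty. Otherwise let $a_i$ be the most common value of $\mu_i$ on $H_{i-1}^t$. Let $W$ be the set of all coordinates of the tuples in $H_{i-1}^t$ with this value. These tuples lie in $W^t$, so $|W|^t\ge2^{-t}|H_{i-1}|^t$. Hence $H_i=H_{i-1}\setminus W$ has at most half the size of $H_{i-1}$, and $H_g$ is empty.
\end{proof}

\subsection{The hard graphs}\label{sec:graphs}
Fix $n,s,\nu$ and an $(r+1,s)$-protocol as in Lemma~\ref{lem:main}. In this subsection, ``message'' always means first-round message. Set
\[
b=s^3,\qquad m=s^6,\qquad q=s^7,\qquad g=2q+1,\qquad t=3q.
\]
All five numbers are at most $\nu/2$. A \emph{block} will be a set of $b$ vertices, and a \emph{column} will be a single vertex.

\paragraph{The layout.} There are two rooted trees of the same shape, the \emph{block tree} and the \emph{column tree}. In each, the root has $g$ children called \emph{relays}. Relay $i$ has $t\nu$ children called \emph{leaves}, indexed by $(i,j,v)$ with $j\in[t]$ and $v\in[\nu]$. We call the nodes of the trees \emph{sites}. Each leaf owns $\nu^{12}$ \emph{tokens}, and each relay owns $\nu^{36}$ tokens. These positions will be filled as follows.
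\begin{center}
\begin{tabular}{l|l|l}
 & a site is & a token is\\\hline
block tree & a block & a column\\
column tree & a set of $m$ columns & a block
\end{tabular}
\end{center}
The leaves $(i,j,\cdot)$ of both trees together form \emph{copy} $(i,j)$. Each tree has at most $\nu^3$ sites. The layout needs $M\le\nu^{38}$ blocks and at most $\nu^{38}$ columns.

\paragraph{Attaching columns to blocks.} Set aside a \emph{hub} vertex $o$ and a set $\Cc$ of $\nu^{78}$ vertices, called columns. Let $\Omega$ be the remaining vertices, so $|\Omega|\ge n/2$. Apply Lemma~\ref{lem:cores} to the message functions $f_c$ of the columns, restricted to neighborhoods inside $\Omega$. This gives disjoint cores $T_c\subseteq\Omega$ of size at most $s$, and values $\gamma_c$.

Choose $M$ disjoint blocks of size $b$ in $\Omega$ uniformly at random. Some block meets some core with probability at most $|\Cc|sMb/|\Omega|\le2\nu^{-3}$. Since $b\ge3s\cdot Ks\log(2s)$, a given block contains no petal for a given column with probability at most $2^{-3s}\le n^{-3}$. We can therefore fix the blocks so that they miss all cores, and so that for every column $c$ and block $B$ there is a nonempty $P(c,B)\subseteq B$ with
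\begin{equation}\label{eq:coltoken}
f_c\big(T_c\cup P(c,B)\big)=\gamma_c.
\end{equation}
To \emph{attach $c$ to $B$} is to join $c$ to every vertex of $P(c,B)$. In all our graphs, each block also carries a path through its vertices in increasing order.

\paragraph{Attaching blocks to sets of columns.} For a block $B$ and $S\subseteq\Cc$, let $F_B(S)\in\bool^{bs}$ list the messages of the vertices of $B$ when exactly the columns in $S$ are attached to $B$, and $B$ has no other edges besides its path. Apply Lemma~\ref{lem:cores} to these $M$ functions, with ground set $\Cc$. This gives disjoint cores $Z_B\subseteq\Cc$ of size at most $bs=s^4$, and values $\gamma_B$.

For an $m$-set $C\subseteq\Cc$, let $S(B,C)$ be the lexicographically first nonempty subset of $C\setminus Z_B$ with
\begin{equation}\label{eq:blocktoken}
F_B\big(Z_B\cup S(B,C)\big)=\gamma_B.
\end{equation}
If there is none, let $S(B,C)=\emptyset$. To \emph{attach $B$ to $C$} is to attach every column of $S(B,C)$ to $B$. The edges this creates depend only on $B$ and $C$, and not on their positions in the layout.

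\paragraph{Fixed edges.} An \emph{assignment} fills the block positions of the layout with the $M$ blocks, and the column positions with distinct columns. Given an assignment, the following edges are always present.
\begin{itemize}
\item Each block, and each site of the column tree, carries a path through its vertices in increasing order.
\item The hub is joined to the least vertex of each root, of each relay, and of each leaf $(i,j,1)$ of the block tree.
\item Each token that is a column $c$ is joined to its core $T_c$. For each token that is a block $B$, the columns of its core $Z_B$ are attached to $B$.
\item The hub is joined to every other vertex that is in no site, no token, and no core of a token.
\end{itemize}

\paragraph{Ports.} The \emph{ports} of a leaf or relay are the objects that may be attached to it. They are divided into inputs and outputs.
\begin{itemize}
\item The outputs of a leaf or relay are the tokens it owns.
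\item The inputs of a relay are the tokens owned by its children.
\item The inputs of a leaf of the block tree are the $\nu m$ columns in the column-tree leaves of its copy.
\item The inputs of a leaf of the column tree are the $\nu$ block-tree leaves of its copy.
\end{itemize}
So all ports of a block-tree site are columns, and all ports of a column-tree site are blocks. A \emph{pattern} on a set of ports specifies which of them are attached to the site. Let $U_\sigma$ be the set of ports of site $\sigma$. We define
\[
\Phi_\sigma:\bool^{U_\sigma}\to\bool^q
\]
to give the messages of the vertices of $\sigma$ when its edges are its path, its edge to the hub if it has one, and the attachments specified by the pattern. We pad with zeros if necessary.

\begin{lemma}\label{lem:assign}
There is an assignment with the following properties.
\begin{enumerate}[(a)]
\item No column in the layout belongs to any core $Z_B$.
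\item $S(B,C)\ne\emptyset$ for every block $B$ and every site $C$ of the column tree.
\item Every leaf or relay $\sigma$ has a map $\out_\sigma$ from input patterns to output patterns, taking at most $2^{q+1+s}$ values, such that $\Phi_\sigma(x,\out_\sigma(x))$ does not depend on $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fill the block positions by a uniformly random bijection. Independently, fill the column positions by a uniformly random injection into $\Cc$.

Property (a) fails with probability at most $\nu^{38}\cdot Ms^4/|\Cc|\le1/\nu$.

Each site of the column tree is a uniformly random $m$-subset of $\Cc$, and $m\ge3s\cdot Ks^4\log(2s^4)$. By Lemma~\ref{lem:cores}, property (b) fails with probability at most $M\nu^3n^{-3}\le1/\nu$.

For (c), fix a leaf or relay position $\sigma$. Condition on the vertices that fill $\sigma$ and on the unordered set $U_\sigma$ of objects that fill its ports. This determines $\Phi_\sigma$, because the edges created by an attachment depend only on the two objects being attached. All ports of $\sigma$ are of the same kind, so permuting the objects among these ports preserves the conditional distribution of the assignment. The set of inputs is therefore a uniformly random subset of $U_\sigma$ of a fixed size $k$, and Lemma~\ref{lem:absorb} applies.

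For a leaf, $k\le\nu^2$ and $|U_\sigma|\ge\nu^{12}$. For a relay, $k=t\nu^{13}\le\nu^{14}$ and $|U_\sigma|\ge\nu^{36}$. In both cases the failure probability is at most $8\nu^{-7/2}$. On success, $\out_\sigma$ takes at most $k2^{q+1}\le2^{q+1+s}$ values, since $k\le n\le2^s$. There are at most $2\nu^3$ sites, so the total failure probability is at most $2/\nu+16\nu^{-1/2}<1$.
\end{proof}

Fix this assignment and these maps from now on.

\paragraph{The graph $G(\Xb)$.} Let $\Xb=(X_{ij})_{i\in[g],j\in[t]}$ be a list of graphs on $[\nu]$. We obtain $G(\Xb)$ from the fixed edges in three steps.
\begin{enumerate}
\item For all $i,j,u,v$ such that $u=v$ or $uv$ is an edge of $X_{ij}$, attach leaf $(i,j,u)$ of the block tree to leaf $(i,j,v)$ of the column tree. This determines the input pattern of every leaf.
\item For each leaf $\sigma$ with input pattern $x$, attach to $\sigma$ the tokens specified by $\out_\sigma(x)$. Attach its other tokens to its parent. This determines the input pattern of every relay.
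\item Do the same for each relay, attaching its other tokens to the root of its tree.
\end{enumerate}
The output pattern of a leaf or relay is its \emph{state}. Two states can be written with $2(q+1+s)\le3q$ bits. Let $V_{ijv}$ be the set of $b+m$ vertices in the two leaves indexed by $(i,j,v)$.

\begin{lemma}\label{lem:props}
The graphs $G(\Xb)$ have the following properties.
\begin{enumerate}[(i)]
\item $G(\Xb)$ is connected if and only if every $X_{ij}$ is connected.
\item $N_{X_{ij}}(v)$ determines the states of the two leaves $(i,j,v)$ and the neighborhoods of all vertices in $V_{ijv}$.
\item The states of the leaves below a relay determine its state. The states of all leaves determine the neighborhood of every vertex that is not in a leaf.
\item The messages of all vertices outside the two roots are the same for every $\Xb$. The messages of the roots are determined by the states of the relays.
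\end{enumerate}
\end{lemma}

\begin{proof}
The sites, the tokens and the cores of tokens are pairwise disjoint, by the choice of the blocks and Lemma~\ref{lem:assign}(a). Every attachment creates at least one edge, by Lemma~\ref{lem:assign}(b) and because petals are nonempty.

(i) Every site is connected by its path. A token and its core form a connected subgraph that is attached to exactly one site and has no other outgoing edges, so tokens do not affect connectivity. The roots, the relays and all unused vertices are connected to the hub. Each $V_{ijv}$ is connected, by the case $u=v$ of step~1. For $u\ne v$, there is an edge between $V_{iju}$ and $V_{ijv}$ exactly when $uv\in X_{ij}$. Apart from edges to tokens, the only edge leaving copy $(i,j)$ joins $V_{ij1}$ to the hub. This proves (i).

(ii) The input patterns of the two leaves depend only on $N_{X_{ij}}(v)$. They determine the states, and the input and output patterns of a site determine the neighborhoods of its vertices.

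(iii) The input pattern of a relay is the complement of the output patterns of its children, and it determines the relay's state. All states together determine where every token is attached. Every edge with an endpoint outside the leaves is either fixed or comes from attaching a token.

(iv) Leaves and relays send fixed messages by Lemma~\ref{lem:assign}(c). A token that is a column $c$ sends $\gamma_c$ by~\eqref{eq:coltoken}. A token that is a block $B$ sends $\gamma_B$ by~\eqref{eq:blocktoken}. The hub, the cores of tokens and the unused vertices have fixed neighborhoods. The only variable edges at a root come from tokens owned by relays.
\end{proof}

\subsection{Main lemma (Lemma~\ref{lem:main})}\label{sec:mainlemma}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Let $s'=s^8$. Suppose for a contradiction that the family of all graphs on $[\nu]$ is $(r,s')$-hard.

Let $H=\bool^{(b+m)s}$ be the set of possible first-round messages of the two roots, so $|H|\le2^{2q}<2^g$. For $h\in H$, let $\Pi_h$ be the board on which the roots write $h$ and every other vertex writes its fixed message from Lemma~\ref{lem:props}(iv). For every $\Xb$, the board after one round on $G(\Xb)$ is one of the $\Pi_h$.

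\paragraph{Preparing a copy against a message.} Fix a copy $(i,j)$ and $h\in H$. For $v\in[\nu]$, let $\varphi_v(N_{X_{ij}}(v))$ consist of
\begin{itemize}
\item the states of the two leaves $(i,j,v)$, and
\item the second-round messages that the vertices of $V_{ijv}$ would send if the first-round board were $\Pi_h$.
\end{itemize}
This is well defined by Lemma~\ref{lem:props}(ii), and it has at most $3q+(b+m)s\le5q\le s'$ bits. By Claim~\ref{cl:hard}, there is an $(r-1,s')$-hard family $\Xc_{ij}^h$ of graphs on $[\nu]$ on which every $\varphi_v$ is constant. Choose a connected graph $Y_{ij}^h\in\Xc_{ij}^h$.

\paragraph{Choosing the states of the relays.} For $\hb=(h_1,\dots,h_t)\in H^t$, let $\mu_i(\hb)$ be the pair of states of the two relays numbered $i$ when $X_{ij}=Y_{ij}^{h_j}$ for every $j$. This is well defined by Lemma~\ref{lem:props}(ii) and (iii), and $\mu_i$ takes at most $2^{3q}=2^t$ values. Let $a_1,\dots,a_g$ be given by Lemma~\ref{lem:cover}. Let $h^*\in H$ be the first-round message of the roots when the relays are in these states.

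By Lemma~\ref{lem:cover}, there are tuples $\hb^1,\dots,\hb^g$ with $\mu_i(\hb^i)=a_i$ for every $i$, and a copy $(i^*,j^*)$ with $h^{i^*}_{j^*}=h^*$. Put $\Xc^*=\Xc_{i^*j^*}^{h^*}$. For $X\in\Xc^*$, let $G_X$ be the graph $G(\Xb)$ in which copy $(i^*,j^*)$ holds $X$ and every other copy $(i,j)$ holds $Y_{ij}^{h^i_j}$. The other copies are connected, so by Lemma~\ref{lem:props}(i),
\begin{equation}\label{eq:equiv}
G_X\text{ is connected if and only if }X\text{ is connected.}
\end{equation}

\paragraph{The first two rounds are fixed.} The states of the leaves in copy $(i^*,j^*)$ are the same for all $X\in\Xc^*$, and this family includes $Y_{i^*j^*}^{h^*}$. So for every $X\in\Xc^*$ the relays of $G_X$ are in the states $a_1,\dots,a_g$, and the first-round board is $\Pi_{h^*}$.

Call a vertex \emph{outside} if it is not in $\bigcup_vV_{i^*j^*v}$. By Lemma~\ref{lem:props}(ii) and (iii), the neighborhoods of outside vertices do not depend on $X\in\Xc^*$. Neither, then, do their second-round messages. The second-round messages of the vertices in $V_{i^*j^*v}$ are part of $\varphi_v$ as defined for $h^*$, so they do not depend on $X\in\Xc^*$ either. Hence the board after two rounds is the same for all $G_X$ with $X\in\Xc^*$.

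\paragraph{Simulating the remaining rounds.} We now describe an $(r-1,s')$-protocol for $\Xc^*$. The fixed two-round board and the fixed neighborhoods of the outside vertices are built into the protocol. Vertex $v\in[\nu]$ computes the neighborhoods of $V_{i^*j^*v}$ from $N_X(v)$. In each of the remaining $r-1$ rounds it writes the messages of these vertices, which take $(b+m)s\le s'$ bits. All players and the referee can compute the messages of the outside vertices themselves, so they know the real board after each round. The referee gives the real protocol's answer on $G_X$, which is correct for $X$ by~\eqref{eq:equiv}. This contradicts the hardness of $\Xc^*$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use induction on $r$. If $r=1$ and $s<n^{1/1000}$, then $n\ge Cs^3\log(2s)$ because $s\ge s_0$. Theorem~\ref{thm:one} then shows that there is no protocol.

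Suppose the theorem holds for $r$, and that there is an $(r+1,s)$-protocol with $s<n^{1000^{-(r+1)}}$. Let $\nu=\lfloor n^{1/120}\rfloor$. Since $n>s_0^{1000}$, we have $\nu\ge n^{1/125}$, and so
\[
s^8<n^{1000^{-r}/125}\le\nu^{1000^{-r}}\le\nu.
\]
Lemma~\ref{lem:main} gives an $(r,s^8)$-protocol on $\nu$ vertices. As $s^8\ge\max\{s_0,\log\nu\}$, this contradicts the induction hypothesis.
\end{proof}

Rearranging, a protocol with $s\ge\max\{s_0,\log n\}$ needs
\[
r\ge\log_{1000}\frac{\log n}{\log s}
\]
rounds. This is $\Omega(\log\log n)$ whenever $s\le2^{(\log n)^{0.99}}$, and it is unbounded whenever $s=n^{o(1)}$. Shorter messages are covered by padding them.

\section{Component Counting}\label{sec:count}

The number of components can be estimated to within $\eps n$ in one round. Every vertex of degree at most $1/\eps$ writes its neighborhood, and every other vertex writes a flag. The referee can then list all components with at most $1/\eps$ vertices, and there are at most $\eps n$ others. The messages have $O(\eps^{-1}\log n)$ bits. Our lower bounds carry over to this problem.

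\begin{theorem}[Counting Components]\label{thm:count}
Let $k=\lfloor1/(5\eps)\rfloor$, with $2\le k\le n$. Suppose an $(r,s)$-protocol estimates the number of components of every $n$-vertex graph to within $\eps n$. Then there is an $(r,s)$-protocol for connectivity on $k$ vertices. In particular,
\[
\max\{s,\,s_0,\,\log k\}\ge k^{1000^{-r}},
\]
and $s=\Omega((k/\log k)^{1/3})$ if $r=1$.
\end{theorem}

\begin{proof}
Suppose instead that the family of all graphs on $k$ vertices is $(r,s)$-hard. Divide the vertices into $\lfloor n/k\rfloor$ groups of size $k$, and leave any remaining vertices isolated. We consider only graphs with no edges between groups.

We show by induction on $\rho\le r$ that each group has an $(r-\rho,s)$-hard family, such that the board after $\rho$ rounds is the same for every choice of one graph from each family. For $\rho=0$, take all graphs on each group. Given the fixed board after $\rho<r$ rounds, the next message of each vertex is a function of its neighborhood. Applying Claim~\ref{cl:hard} to each group separately gives the families for $\rho+1$.

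After $r$ rounds, each family contains a connected and a disconnected graph. Choosing the connected graph in every group, or the disconnected graph in every group, gives two inputs with the same board. Their numbers of components differ by at least $\lfloor n/k\rfloor\ge n/(2k)>2\eps n$, so the estimate is wrong on one of them. This contradiction proves the first assertion. The two bounds follow from Theorems~\ref{thm:main} and~\ref{thm:one}.
\end{proof}

\end{document}
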